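\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PF}{\mathscr{P}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Dirichlet series along irrational rotations and the natural boundary
conjecture of Hardy and Littlewood}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

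\begin{abstract}
We settle the case left open by Hardy and Littlewood \cite{HL1,HL2} in their
study of the series $\sum_{n\ge1}B_k(\{n\theta\})n^{-s}$, where $B_k$ is a
Bernoulli polynomial. For quadratic irrational $\theta$ these series are
meromorphic in $\C$, as Hecke \cite{He} discovered for $k=1$. We prove that for
every other irrational $\theta$ they have a natural boundary. In particular,
if $\theta$ is algebraic of degree at least three, then
$\sum_{n\ge1}(\{n\theta\}-\frac12)n^{-s}$ cannot be continued across any point
of the imaginary axis.

More generally, let $F$ be smooth on $[0,1]$, let $k$ be the least index with
$F^{(k-1)}(1)\neq F^{(k-1)}(0)$, and let $\eta\in[1,\infty]$ be the Diophantine
type of $\theta$. We show that
\[
 \sum_{n\ge1}F(\{n\theta+\gamma\})\,n^{-s}
\]
has the natural boundary $\Re s=1-k/\eta$, unless $\theta$ is quadratic and
$\gamma\in\Q(\theta)$, in which case it is meromorphic in $\C$. The same
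dichotomy follows for the zeta functions of Beatty sequences and of plane sectors.

As in the analysis of transfer operators in \cite{CHS}, the Euler--Bernoulli
formula reduces the leading behaviour to a single Bernoulli polynomial, on which
rescaling acts explicitly. We combine this with the right limit method of
\cite{Ag,BS}, applied to an orbit in the space of translated lattices.
\end{abstract}

\section{Introduction}

\subsection{The setting}

Fix an irrational number $\theta$ and a real number $\gamma$. We write $\{x\}$
for the fractional part of $x$, $\|x\|$ for its distance to $\Z$, and
$\ee(x)=e^{2\pi ix}$. For $F\in C^\infty([0,1])$ consider
\begin{equation}\label{ZF}
 Z_F(s)=\sum_{n\ge1}\frac{F(\{n\theta+\gamma\})}{n^s},\qquad \Re s>1 .
\end{equation}
When $\gamma=0$ and $F$ is the Bernoulli polynomial $B_k$, we denote this series
by $Z_k(s)$.

Put $J_j=F^{(j-1)}(1)-F^{(j-1)}(0)$ for $j\ge1$. The \emph{order} of $F$ is the
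least $k$ with $J_k\ne0$, and it is infinite if there is no such $k$. For $F=B_k$
we have $J_k=k!$ and all other $J_j$ vanish.

Let $p_j/q_j$, $j\ge0$, be the convergents of $\theta$, with $q_0=1$. The type
of $\theta$ and the associated abscissas are
\begin{equation}\label{type}
 \eta=\limsup_{j\to\infty}\frac{\log q_{j+1}}{\log q_j}\in[1,\infty],
 \qquad \sigma_k=1-\frac k\eta ,
\end{equation}
where $1/\infty=0$.

\begin{definition}
We call $(\theta,\gamma)$ a \emph{Hecke pair} if $\theta$ is a quadratic
irrational and $\gamma\in\Q(\theta)$.
\end{definition}

\begin{definition}
The line $\Re s=\sigma$ is a \emph{natural boundary} of a function meromorphic
on $\Re s>\sigma$ if the function has no meromorphic continuation to any disk
centred on this line.
\end{definition}

The transfer operator of the map $x\mapsto\{qx\}$, with $q\ge1$ an integer, acts
on $1$-periodic functions by
\[
 (\PF_qf)(x)=\frac1q\sum_{j=0}^{q-1}f\Big(\frac{x+j}{q}\Big).
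\]
It sends $\ee(mx)$ to $\ee(mx/q)$ if $q\mid m$, and to zero otherwise. We
normalize the periodic Bernoulli functions as
\begin{equation}\label{bk}
 b_k(x)=\sum_{m\neq0}\frac{\ee(mx)}{m^k}.\end{equation}
The sum is taken symmetrically, so $b_1=0$ on $\Z$, and
$b_k(x)=-(2\pi i)^kB_k(\{x\})/k!$ for $x\notin\Z$. Raabe's multiplication
formula says that $\PF_qb_k=q^{-k}b_k$. The next lemma, proved in
Appendix~\ref{app:EB}, is the integer base form of the expansion in \cite{CHS}.

\begin{lemma}\label{lem:EB}
Let $F$ have order at least $k$, and put $A=-J_k/(2\pi i)^k$. For $x\notin\Z$,
the difference $F(\{x\})-\int_0^1F$ equals
\begin{equation}\label{f}
 f(x):=A\,b_k(x)+\sum_{m\ne0}d_m\ee(mx),\qquad d_m=O(|m|^{-k-1}).
\end{equation}
Moreover,
\begin{equation}\label{twoterm}
 \sup_x\big|q^k(\PF_qf)(x)-A\,b_k(x)\big|=O(1/q).
\end{equation}
\end{lemma}

\subsection{More on the continued fraction of $\theta$}

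We use the following standard inequalities \cite{Kh}:
\begin{equation}\label{cf}
 \frac1{2q_{j+1}}<|q_j\theta-p_j|<\frac1{q_{j+1}},\qquad
 \|m\theta\|>\frac1{2q_j}\quad(0<|m|<q_j),\qquad q_{j+2}\ge2q_j .
\end{equation}
Put
\[
 r_j=q_{j+1}/q_j,\qquad T_j=\log q_{j+1}.
\]
Then \eqref{type} can be restated as
\begin{equation}\label{type2}
 \limsup_{j\to\infty}\frac{\log r_j}{T_j}=1-\frac1\eta .
\end{equation}
The ratios $r_j$ are bounded exactly when the partial quotients are bounded. In
that case $\eta=1$, and \eqref{cf} gives $\inf_{m\ne0}|m|\,\|m\theta\|>0$.

\begin{lemma}\label{lem:spacing}
If $X>0$, $\alpha\in\R$, $j\geq 0$, and $m$ runs over at most $H$ consecutive
integers, then
\[
 \sum_m(1+X\|m\theta+\alpha\|)^{-2}\ll(1+H/q_j)(1+q_j/X)
\]
with an absolute constant.
\end{lemma}
\begin{proof}
Cut the range into blocks of at most $q_j$ integers. By \eqref{cf}, the points
$m\theta+\alpha$ of one block are $1/(2q_j)$-separated modulo $1$. Hence each
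block contributes $O(1+q_j/X)$.
\end{proof}

\subsection{Three families of numbers of type one}\label{sec:examples}

The case $\eta=1$ is the one which \cite{HL1} leaves open. It contains the
following numbers.
\begin{enumerate}
\item All irrationals with bounded partial quotients. There are uncountably many
of them, and only countably many are quadratic.
\item Lebesgue almost every $\theta$, and also $\theta=e$. Here the partial
quotients are unbounded, but they grow too slowly to affect the type.
\item All real algebraic numbers of degree at least three, by Roth's theorem
\cite{Ro}. We will not need to know whether their partial quotients are bounded.
\end{enumerate}

\section{The Main Results}

\subsection{The natural boundary of $Z_F$}

\begin{theorem}\label{thm:main}
Let $\theta$ be irrational, $\gamma\in\R$, $k\ge1$ and $F\in C^\infty([0,1])$.
\begin{enumerate}
\item[(i)] If $F$ has order at least $k$, then $Z_F(s)-\zeta(s)\int_0^1F$
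extends holomorphically to $\Re s>\sigma_k$.
\item[(ii)] If $F$ has order $k$ and $(\theta,\gamma)$ is not a Hecke pair, then
the line $\Re s=\sigma_k$ is a natural boundary of $Z_F$.
\end{enumerate}
\end{theorem}

We prove this in Section~\ref{sec:proofmain}. Taking $F=B_k$ and $\gamma=0$ gives
the statement conjectured by Hardy and Littlewood.

\begin{corollary}\label{cor:HL}
For every irrational $\theta$ which is not quadratic, and every $k\ge1$, the line
$\Re s=1-k/\eta$ is a natural boundary of $Z_k$. For the non-quadratic numbers in
Section~\ref{sec:examples}, this line is $\Re s=1-k$.
\end{corollary}

\begin{remark}
Hardy and Littlewood \cite{HL1} continued $Z_k$ to $\Re s>\sigma_k$ and proved
that the line $\Re s=\sigma_k$ is singular when $\eta>1$. They expected the same
for every non-quadratic $\theta$ with $\eta=1$, but did not prove it. To the best
of our knowledge this case has remained open, and it is the main new content of
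Theorem~\ref{thm:main}. We also give a proof for $\eta>1$, because $F$ and
$\gamma$ are arbitrary here.
\end{remark}

\begin{remark}
The reduction of general $F$ to a Bernoulli polynomial follows Cornean, Herbst and S{\o}rensen \cite{CHS}. They
expand a smooth function in Bernoulli polynomials, on which the transfer operator
of a $\beta$-map acts explicitly. In this way they find that $F(1)-F(0)$ controls
the second term of the iterates. Here \eqref{twoterm} plays that role: a large
partial quotient makes our sums concentrate on $\PF_{q_j}f$, and hence on one
Bernoulli function, whatever $F$ is. For bounded partial quotients the same
expansion reduces the problem to $b_k$. We then
study a flow on a compact set of translated lattices.

The principle that analytic continuation constrains the limits of translates of
the coefficients is due to Agmon \cite{Ag}, who also normalized unbounded
coefficients by an envelope. It was developed by Breuer and Simon \cite{BS}, and
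applied along orbits of interval maps in \cite{BMS}. Lemma~\ref{lem:pair} below
is a version for flows of the classical existence of asymptotic pairs in
infinite expansive systems \cite{GH}.
\end{remark}

\begin{remark}
The periodic function $F(\{x\})$ has one singular point per period. Functions
with several singular points are not covered, since their leading terms may cancel.
\end{remark}

\subsection{Meromorphic continuation for Hecke pairs}

The exception in Theorem~\ref{thm:main} cannot be reduced.

\begin{theorem}\label{thm:hecke}
Let $(\theta,\gamma)$ be a Hecke pair. There is $T>0$ such that, for every
$F\in C^\infty([0,1])$, the function $Z_F(s)-\zeta(s)\int_0^1F$ extends
meromorphically to $\C$. Its poles are simple and lie in
$\{-j+2\pi il/T:\ j,l\in\Z,\ j\ge0\}$.
\end{theorem}

See Section~\ref{sec:proofhecke} for the proof.

\begin{remark}
For $\gamma=0$ and $F=B_k$ the continuation goes back to \cite{He,HL1,HL2}, and
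we regard Theorem~\ref{thm:hecke} as essentially classical. It is included
because it completes the classification and follows quickly from the same lemmas.
\end{remark}

\subsection{Zeta functions of Beatty sequences and of sectors}

\begin{corollary}\label{cor:apps}
Let $\theta>0$ be irrational.
\begin{enumerate}
\item[(i)] Let $\theta+\gamma\ge1$. If $(\theta,\gamma)$ is a Hecke pair, then
$\sum_{n\ge1}\lfloor n\theta+\gamma\rfloor^{-s}$ extends meromorphically to
$\C$. Otherwise it extends meromorphically to $\Re s>-1/\eta$, and the line
$\Re s=-1/\eta$ is a natural boundary.
\item[(ii)] Let $R$ be a real binary form of degree $d\ge1$ with $R(x,1)>0$ on
$[0,\theta]$. If $\theta$ is quadratic, then
\[
 \sum_{n\ge1}\ \sum_{1\le m\le\theta n}R(m,n)^{-s}
\]
extends meromorphically to $\C$. Otherwise it extends meromorphically to
$\Re s>\sigma_1/d$, and the line $\Re s=\sigma_1/d$ is a natural boundary.
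\end{enumerate}
\end{corollary}

This is deduced in Section~\ref{sec:proofapps}. Continuation for quadratic
$\theta$ was studied by Sourmelidis \cite{So} for Beatty sequences and by Mahler
\cite{Ma} for sectors. Our contribution is the converse, for every non-quadratic
$\theta$.

\section{Proofs of the Main Results}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proofmain}

Let $f$ be as in \eqref{f}, with Fourier coefficients $c_m=Am^{-k}+d_m$ for
$m\neq0$. At most one $n$ satisfies $n\theta+\gamma\in\Z$. Therefore
$Z_F(s)-\zeta(s)\int_0^1F$ differs by an entire function from
\[
 Z(s)=\sum_{n\ge1}f(n\theta+\gamma)\,n^{-s}.
\]
A \emph{weight} is a complex valued function $W\in C_c^\infty((0,\infty))$, and
$\widehat W(y)=\int W(u)\ee(-uy)\dd u$. We always write $X=e^t$, and we define
\begin{equation}\label{G}
 G(t)=G_W(t)=X^{k-1}\sum_{n\ge1}f(n\theta+\gamma)\,W(n/X),\qquad
 \kappa=k\Big(1-\frac1\eta\Big).
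\end{equation}
The function $G$ is continuous and vanishes near $-\infty$. Implied constants may
depend on $\theta,\gamma,F,k,W$ and on the exponents in an estimate, but not on
$t$ or on the index of a convergent. Termwise integration gives, for $\Re z>k$,
\begin{equation}\label{mellin}
 \Phi_W(z):=\int_\R G(t)e^{-zt}\dd t=Z(s)\int_0^\infty W(u)u^{s-1}\dd u,
 \qquad s=z+1-k .
\end{equation}
The line $\Re s=\sigma_k$ corresponds to $\Re z=\kappa$.

Fix an even function $\chi\in C_c^\infty((-2,2))$ with $0\le\chi\le1$ and
$\chi=1$ on $[-1,1]$. Let $K$ be the inverse Fourier transform of
$(1-\chi(x))x^{-k}$. The following two lemmas are proved in
Appendix~\ref{app:split}.

\begin{lemma}\label{lem:split}
The function $K$ is bounded, has one-sided limits at $0$, and agrees with a
Schwartz function outside any neighbourhood of $0$. For $X\ge1$,
\begin{equation}\label{split}
\begin{aligned}
 G(t)={}&A\sum_{n,l\in\Z}W(n/X)\,K\big(X(n\theta+\gamma+l)\big)\\
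 &+X^k\sum_{m\ne0}\sum_{l\in\Z}c_m\,\chi(m/X)\,\ee(m\gamma)\,
 \widehat W\big(X(l-m\theta)\big)+O(1).
\end{aligned}
\end{equation}
The error term is absent if all $d_m$ vanish.
\end{lemma}

\begin{lemma}\label{lem:size}
Let $\nu\ge0$, $p=p_\nu$, $q=q_\nu$, $Q=q_{\nu+1}$ and
$\rho_\nu=Q(p-q\theta)$. Put
\[
 \Sigma_\nu(X)=\sum_{j<\nu}r_j^k\Big(\frac{q_{j+1}}X\Big)^2,\qquad
 h_\nu(w)=e^{kw}\int q^k(\PF_qf)(q\gamma-\rho_\nu e^wu)\,W(u)\dd u .
\]
If $q\le X<Q$, then
\begin{equation}\label{upper}
 |G(t)|\ll(X/q)^k\big(1+\log\min\{X/q,\,Q/X\}\big)+\Sigma_\nu(X).
\end{equation}
If $X=Qe^w\ge q$, then
\begin{equation}\label{profile}
 \big|G(T_\nu+w)-r_\nu^k\,h_\nu(w)\big|\ll\Sigma_\nu(X)+e^{(k+1)|w|}.
\end{equation}
\end{lemma}

\noindent\emph{Proof of (i).} Let $\varepsilon>0$. By \eqref{type2} we have
$r_j^k\ll q_{j+1}^{\kappa+\varepsilon}$. Since the $q_j$ grow geometrically,
\begin{equation}\label{Sigma}
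 \Sigma_\nu(X)\ll q_\nu^{\kappa+\varepsilon}\qquad(X\ge q_\nu).
\end{equation}
Also, \eqref{type} gives $(X/q_\nu)^k\ll X^{\kappa+\varepsilon}$ for
$q_\nu\le X<q_{\nu+1}$. Hence \eqref{upper} implies, for every $\varepsilon>0$,
\begin{equation}\label{growth}
 |G(t)|\ll e^{(\kappa+\varepsilon)t}\qquad(t\in\R).
\end{equation}
Thus $\Phi_W$ is holomorphic on $\Re z>\kappa$. At any given $s$ we may choose
$W$ so that the last integral in \eqref{mellin} does not vanish. This proves (i).

\medskip
\noindent\emph{Proof of (ii).} Now $A\ne0$. Suppose that $Z$ continues
meromorphically to a disk centred on $\Re s=\sigma_k$. Poles are isolated, so
there are $\tau_0\in\R$ and $0<\varrho\le1$ such that every $\Phi_W$ continues
holomorphically to a neighbourhood of the rectangle
\begin{equation}\label{rect}
 |\Re z-\kappa|\le\varrho,\qquad|\Im z-\tau_0|\le2\varrho .
\end{equation}
Let $I=(\tau_0-\varrho,\tau_0+\varrho)$, and let $\mathcal S_I$ be the set of
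functions $\psi(t)=\int\varphi(\tau)e^{-i\tau t}\dd\tau$ with
$\varphi\in C_c^\infty(I)$. We say that a bounded function $g$ on $\R$ \emph{has a
gap} if $\int g\psi=0$ for all $\psi\in\mathcal S_I$. We need two analytic facts,
whose proofs are in Appendix~\ref{app:gap}.

\begin{lemma}\label{lem:unique}
If $g$ is bounded and continuous, has a gap, and is $O(e^{-t})$ as
$t\to+\infty$, then $g=0$.
\end{lemma}

\begin{lemma}\label{lem:cont}
Assume the continuation to \eqref{rect}, and let $T\ge1$.
\begin{enumerate}
\item[(a)] If $\kappa=0$ and $\psi\in\mathcal S_I$, then
$\int G(t)e^{-\varepsilon t}\psi(t-T)\dd t=O_\psi(1/T)$, uniformly for
$0<\varepsilon\le\varrho$.
\item[(b)] There is $c>0$ such that
$\int G(t)e^{-(\kappa+i\tau)t}e^{-(t-T)^2/(4T)}\dd t=O(e^{-cT})$, uniformly for
$\tau\in I$.
\end{enumerate}
\end{lemma}

The expansion \eqref{twoterm} identifies the limits of the functions $h_\nu$.

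\begin{lemma}\label{lem:profile}
For every weight, $|h_\nu(w)|\ll\min\{e^{kw},e^{-w}\}$. Given any sequence of
indices $\nu\to\infty$, there are a subsequence and a weight for which $h_\nu$
converges pointwise to a continuous function $h$ with $h(0)\neq0$.
\end{lemma}
\begin{proof}
By \eqref{twoterm} the functions $q^k\PF_qf$ are uniformly bounded, which gives
the bound $e^{kw}$. By \eqref{cf} we have $\frac12<|\rho_\nu|<1$. The bound for
$w\ge0$ therefore follows from the rapid decay of $\widehat W$ and the formula
\begin{equation}\label{hfourier}
 h_\nu(w)=e^{kw}\sum_{a\in\Z\setminus\{0\}}q^kc_{aq}\,\ee(aq\gamma)\,
 \widehat W(a\rho_\nu e^w).
\end{equation}
Pass to a subsequence on which $\rho_\nu\to\rho\ne0$ and
$q_\nu\gamma\to\omega$ modulo $1$. By \eqref{twoterm} and bounded convergence,
\[
 h_\nu(w)\longrightarrow h(w)=Ae^{kw}\int b_k(\omega-\rho e^wu)\,W(u)\dd u
\]
for every weight. This function is continuous. Since $b_k\neq0$ almost
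everywhere, we can choose $W$ with $h(0)\ne0$.
\end{proof}

We now reach a contradiction in each of three cases.

\subsubsection*{Case 1: $\eta>1$.}

Here $0<\kappa\le k$. By \eqref{type2} we can let $\nu\to\infty$ so that, with
$T=T_\nu$,
\[
 r_\nu^k=e^{(\kappa+o(1))T},\qquad q_\nu=e^{(1/\eta+o(1))T}.
\]
Take a subsequence and a weight from Lemma~\ref{lem:profile}, and put
\[
 g_\nu(w)=r_\nu^{-k}G(T+w)\,e^{-\kappa w-w^2/(4T)},\qquad
 g_\nu^0(w)=h_\nu(w)\,e^{-\kappa w-w^2/(4T)} .
\]
The functions $g_\nu^0$ are uniformly bounded and converge pointwise to
$h(w)e^{-\kappa w}$. We claim that $\|g_\nu-g_\nu^0\|_{L^1}\to0$.

Choose $\delta>0$ so small that
\[
 \delta<1-1/\eta,\qquad
 \kappa\delta+\max\{(\kappa+\delta)/\eta,\ (k+1)\delta\}<\kappa .
\]
For $|w|\le\delta T$ and large $\nu$ we have $e^{T+w}\ge q_\nu$. By
\eqref{profile} and \eqref{Sigma},
\[
 |g_\nu(w)-g_\nu^0(w)|\ll r_\nu^{-k}e^{\kappa\delta T}
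 \big(q_\nu^{\kappa+\delta}+e^{(k+1)\delta T}\big),
\]
which is exponentially small in $T$. For $|w|>\delta T$ we have
$w^2/(4T)\ge\delta|w|/4$, and \eqref{growth} gives
\[
 |g_\nu(w)|\ll e^{o(T)}e^{\varepsilon(T+|w|)}e^{-\delta|w|/4}\ll e^{-\delta|w|/8}
\]
if $\varepsilon$ is small in terms of $\delta$. The last bound also holds for
$g_\nu^0$. This proves the claim.

By Lemma~\ref{lem:cont}(b),
$\int g_\nu(w)e^{-i\tau w}\dd w=O(e^{o(T)-cT})$ uniformly for $\tau\in I$. Hence
$\int g_\nu\psi\to0$, and so $\int g_\nu^0\psi\to0$, for every
$\psi\in\mathcal S_I$. Thus $h(w)e^{-\kappa w}$ has a gap. It vanishes by
Lemma~\ref{lem:unique}, contrary to $h(0)\ne0$.

\subsubsection*{Case 2: $\eta=1$ and the partial quotients are unbounded.}

Now $\kappa=0$. The first term of \eqref{upper} is
$O(r_\nu^k(X/Q)^{1/2})$, so
\begin{equation}\label{envelope}
 |G(t)|\ll\sum_{j\ge0}r_j^k\,e^{-|t-T_j|/2}\qquad(t\in\R).
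\end{equation}
For $0<\varepsilon\le\min\{\varrho,1/4\}$ define
\[
 N_\varepsilon=\max_{j\ge0}r_j^ke^{-\varepsilon T_j}.
\]
The maximum exists because $\log r_j=o(T_j)$. Let $\nu=\nu(\varepsilon)$ be an
index where it is attained. Since the $r_j$ are unbounded,
$N_\varepsilon\to\infty$ as $\varepsilon\to0$. Consequently $r_\nu\to\infty$ and
$\nu\to\infty$. Choose a sequence $\varepsilon\to0$ and a weight according to
Lemma~\ref{lem:profile}, and put
\[
 g_\varepsilon(w)=N_\varepsilon^{-1}G(T_\nu+w)e^{-\varepsilon(T_\nu+w)}
 =r_\nu^{-k}G(T_\nu+w)e^{-\varepsilon w}.
\]
From \eqref{envelope} and $T_{j+2}\ge T_j+\log2$ we obtain
\[
 |G(t)|e^{-\varepsilon t}\ll N_\varepsilon\sum_je^{-|t-T_j|/4}\ll N_\varepsilon ,
\]
so the functions $g_\varepsilon$ are uniformly bounded.

The choice of $\nu$ implies $r_j\le r_\nu$ for $j<\nu$. Fix $w$ and let
$X=q_{\nu+1}e^w$. For small $\varepsilon$ we have $X\ge q_\nu$ and
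\[
 \Sigma_\nu(X)\ll r_\nu^k(q_\nu/X)^2=r_\nu^{k-2}e^{-2w}.
\]
Therefore \eqref{profile} gives $g_\varepsilon(w)\to h(w)$. On the other hand,
Lemma~\ref{lem:cont}(a) gives $\int g_\varepsilon\psi\to0$ for
$\psi\in\mathcal S_I$. So $h$ has a gap, and Lemma~\ref{lem:unique} again
contradicts $h(0)\ne0$.

\subsubsection*{Case 3: the partial quotients are bounded.}

Here $\eta=1$ and $\kappa=0$. The function $F-J_kB_k/k!$ has order at least
$k+1$. By (i), its Dirichlet series is meromorphic on $\Re s>-k$, and this
half-plane contains the line $\Re s=\sigma_k$. It is therefore enough to treat
$f=b_k$, for which \eqref{split} is an exact formula. We now express that formula
in terms of lattices.

A \emph{grid} is a set $P=\xi+\Lambda\subset\R^2$, where $\Lambda$ is a lattice
of covolume one. Its dual lattice $\Lambda^*$ is the rotation of $\Lambda$ by a
right angle. Grids form a homogeneous space of the affine group
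$\mathrm{SL}_2(\R)\ltimes\R^2$, and $P_j\to P$ means that $P_j=\mathsf g_jP$ with
$\mathsf g_j\to\mathrm{id}$ in this group. We use the maps
\[
 a_t(u,v)=(e^{-t}u,e^tv),\quad S_{b,c}(u,v)=(u+bv+c,v),\quad
 U_{b,c}(u,v)=(u,v+bu+c),
\]
which satisfy
\begin{equation}\label{conj}
 a_tS_{b,c}a_{-t}=S_{e^{-2t}b,\,e^{-t}c},\qquad
 a_tU_{b,c}a_{-t}=U_{e^{2t}b,\,e^{t}c}.
\end{equation}
Call $P$ \emph{admissible} if $|uv|$ is bounded away from zero on
$\Lambda\setminus\{0\}$. Put $K^\flat(x)=\chi(x)x^{-k}$ and
\begin{equation}\label{E}
 E_W(P)=\sum_{\substack{(u,v)\in P\\ v\ne0}}W(u)K(v)
 +\sum_{\substack{(y,x)\in\Lambda^*\\ x\ne0}}
 \widehat W(y)K^\flat(x)\,\ee\big((y,x)\cdot\xi\big).
\end{equation}
The grid attached to our problem is
\[
 P_*=\{(n,\ n\theta+l+\gamma):\ n,l\in\Z\}.
\]
For $a_tP_*$ we may take $\xi=(0,X\gamma)$, and the dual lattice consists of the
vectors $(X(l-m\theta),m/X)$. At most one point of $P_*$ lies on the axis $v=0$,
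and its term in \eqref{split} vanishes for large $t$. Hence
\begin{equation}\label{GE}
 G_W(t)=E_W(a_tP_*)\qquad\text{for all large }t .
\end{equation}

Let $\Omega$ be the set of limit points of $a_tP_*$ as $t\to+\infty$. The next
four lemmas assume that the partial quotients are bounded, but they do not use
the continuation to \eqref{rect}. They are proved in Appendix~\ref{app:grids},
where we also check that \eqref{E} converges for all the grids involved.

\begin{lemma}\label{lem:limit}
The function $G_W$ is bounded. The set $\Omega$ is nonempty, compact and
invariant under all $a_t$, and its elements are admissible. For each $P\in\Omega$
there are $t_j\to\infty$, $u_P\in\R$ and $C_P\in\C$ such that, for all $W$ and $t$,
\[
 \lim_{j\to\infty}G_W(t_j+t)=g_{P,W}(t):=E_W(a_tP)+C_P\,W(e^{-t}u_P).
\]
The function $g_{P,W}$ is continuous.
\end{lemma}

\begin{lemma}\label{lem:taylor}
Let $P$ be admissible, and let $P'=S_{b,c}P$ be either admissible or equal to
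$P_*$. For every $N\ge1$,
\[
 E_W(a_tP')=\sum_{j=0}^{N-1}e^{-jt}E^{(j)}(a_tP)+O(e^{-Nt})\qquad(t\ge0).
\]
Here the $E^{(j)}$ are functions on the orbit of $P$, bounded and continuous in
$t$, and $E^{(0)}=E_W$.
\end{lemma}

\begin{lemma}\label{lem:bohr}
Let $P=\xi+\Lambda$ be admissible and let $(y_0,x_0)\in\Lambda^*\setminus\{0\}$.
Let $V\ge0$ be a weight with integral one, and put
$W_L(u)=L^{-1}V(u/L)\ee(y_0u)$. Then
\[
 \lim_{L\to\infty}E_{W_L}(P)=x_0^{-k}\,\ee\big((y_0,x_0)\cdot\xi\big).
\]
\end{lemma}

\begin{lemma}\label{lem:pair}
If $(\theta,\gamma)$ is not a Hecke pair, then there are $P\in\Omega$ and
$(b,c)\neq(0,0)$ such that $S_{b,c}P\in\Omega$.
\end{lemma}

Take $P=\xi+\Lambda$ and $P'=S_{b,c}P$ from Lemma~\ref{lem:pair}. Since $G_W$ is
bounded, we may let $\varepsilon\to0$ in Lemma~\ref{lem:cont}(a). Together with
Lemma~\ref{lem:limit}, this shows that $g_{P,W}$ and $g_{P',W}$ both have a gap.
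Their difference is $O(e^{-t})$ as $t\to+\infty$, by Lemma~\ref{lem:taylor} and
because $W$ vanishes near $0$. Lemma~\ref{lem:unique} now gives
$g_{P,W}=g_{P',W}$. At $t=0$ this reads
\begin{equation}\label{equal}
 E_W(P)+C_PW(u_P)=E_W(P')+C_{P'}W(u_{P'})\qquad\text{for every weight }W .
\end{equation}

The dual lattice of $P'$ consists of the vectors $(y,x-by)$ with
$(y,x)\in\Lambda^*$, and
\begin{equation}\label{dualshear}
 (y,x-by)\cdot S_{b,c}\xi=(y,x)\cdot\xi+cy .
\end{equation}
Insert the weights $W_L$ into \eqref{equal} and let $L\to\infty$. By
Lemma~\ref{lem:bohr},
\[
 x^{-k}=(x-by)^{-k}\,\ee(cy)\qquad\text{for all }(y,x)\in\Lambda^*\setminus\{0\}.
\]
Taking absolute values and using $y\ne0$, we get $b(by-2x)=0$. Since $\Lambda^*$
is not contained in a line, $b=0$. Then $\ee(cy)=1$ for all first coordinates $y$
of $\Lambda^*$. By admissibility these form a subgroup of $\R$ of rank two, which
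is dense. Hence $c=0$. This contradicts $(b,c)\ne(0,0)$ and completes the
proof.\qed

\subsection{Proof of Theorem~\ref{thm:hecke}}\label{sec:proofhecke}

A quadratic irrational has bounded partial quotients. For any $N$, the function
$F-\sum_{j<N}J_jB_j/j!$ has order at least $N$, so Theorem~\ref{thm:main}(i)
handles it on $\Re s>1-N$. It remains to treat $f=b_k$.

Let $M=\Z+\theta\Z$, let $\mathcal O$ be the ring of integers of $\Q(\theta)$,
and denote Galois conjugation by a prime. Choose an integer $D\ge1$ with
$D\theta,D\gamma\in\mathcal O$ and $D\mathcal O\subset M$. A suitable power
$\lambda>1$ of the fundamental unit satisfies $\lambda\lambda'=1$ and
$\lambda\equiv1$ modulo $D^2\mathcal O$. Then $\lambda(\gamma+M)=\gamma+M$. Put
\[
 P_0=\Big\{\Big(\frac{-\alpha'}{\theta-\theta'},\ \alpha\Big):\
 \alpha\in\gamma+M\Big\},\qquad
 b=\frac1{\theta-\theta'},\qquad c=-\frac{\gamma-\gamma'}{\theta-\theta'} .
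\]
Substituting $\alpha=\gamma+n\theta+l$ shows that $S_{b,c}P_0=P_*$. The grid
$P_0$ is admissible because $|\alpha\alpha'|\ge D^{-2}$ for
$\alpha\in M\setminus\{0\}$. It satisfies $a_TP_0=P_0$ with $T=\log\lambda$.

By \eqref{GE} and Lemma~\ref{lem:taylor},
\[
 G_W(t)=\sum_{j<N}e^{-jt}\pi_j(t)+O(e^{-Nt})\qquad(t\ge0),
\]
where the $\pi_j$ are continuous and $T$-periodic. For $\Re z>0$,
\[
 \int_0^\infty\pi_j(t)e^{-(z+j)t}\dd t
 =\frac1{1-e^{-(z+j)T}}\int_0^T\pi_j(t)e^{-(z+j)t}\dd t .
\]
Since $N$ is arbitrary, $\Phi_W$ is meromorphic in $\C$, with at most simple
poles at the points $-j+2\pi il/T$. The theorem follows from \eqref{mellin} by
varying $W$.\qed

\subsection{Proof of Corollary~\ref{cor:apps}}\label{sec:proofapps}

(i). With $F(x)=\gamma-x$ we have
$\lfloor n\theta+\gamma\rfloor=n\theta+F(\{n\theta+\gamma\})$. For $N\geq2$, the
binomial expansion gives
\[
 \sum_{n\ge1}\lfloor n\theta+\gamma\rfloor^{-s}
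 =\sum_{j=0}^{N}\binom{-s}{j}\theta^{-s-j}Z_{F^j}(s+j)+\mathcal R_N(s),
\]
where $\mathcal R_N$ is holomorphic on $\Re s>-N$. For a Hecke pair, apply
Theorem~\ref{thm:hecke}. Otherwise, the term $j=1$ has the natural boundary
$\Re s=\sigma_1-1=-1/\eta$, because $F$ has order one. The term $j=0$ is
$\theta^{-s}\zeta(s)$, and the remaining terms are meromorphic on
$\Re s>-1-1/\eta$ by Theorem~\ref{thm:main}(i).

(ii). Put $g_s(x)=R(x,1)^{-s}$. For $N\ge2$, the Euler--Maclaurin formula gives
\[
 \sum_{1\le m\le\theta n}g_s(m/n)=n\int_0^\theta g_s
 +\sum_{j=1}^N\frac{(-1)^j}{j!\,n^{j-1}}
 \Big(B_j(\{n\theta\})g_s^{(j-1)}(\theta)-B_j(0)g_s^{(j-1)}(0)\Big)+O(n^{-N}),
\]
locally uniformly in $s$. Multiply by $n^{-ds}$ and sum over $n$. The error gives
a function holomorphic on $\Re(ds)>1-N$. The terms without $\{n\theta\}$ give
shifted zeta functions with entire coefficients. What remains is
\[
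 \sum_{j=1}^N\frac{(-1)^j}{j!}\,g_s^{(j-1)}(\theta)\,Z_j(ds+j-1).
\]
For quadratic $\theta$, apply Theorem~\ref{thm:hecke}. Otherwise the term $j=1$
has the natural boundary $\Re(ds)=\sigma_1$, since $g_s(\theta)\neq0$. All other
terms are meromorphic on $\Re(ds)>\sigma_1-1$.\qed

\appendix

\section{The Euler--Bernoulli expansion}\label{app:EB}

We prove Lemma~\ref{lem:EB}. Repeated integration by parts gives, for $0<x<1$,
\[
 F(x)=\int_0^1F+\sum_{j=1}^{N}J_j\frac{B_j(x)}{j!}
 -\int_0^1F^{(N)}(u)\frac{B_N(\{x-u\})}{N!}\dd u ;
\]
see also \cite[Appendix C]{CHS}. Take $N=k+1$. The terms with $j<k$ vanish, and
the term $j=k$ is $Ab_k(x)$. The term $j=k+1$ and the last integral extend to
continuous periodic functions of mean zero. By \eqref{bk}, their Fourier
coefficients are $O(|m|^{-k-1})$. This proves \eqref{f}. Finally,
\[
 q^k(\PF_qf)(x)-Ab_k(x)=q^k\sum_{a\ne0}d_{aq}\,\ee(ax)=O(1/q),
\]
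which is \eqref{twoterm}.\qed

\section{Splitting the smoothed sums}\label{app:split}

\subsection{Proof of Lemma~\ref{lem:split}}

The $j$-th derivative of $(1-\chi(x))x^{-k}$ is $O((1+|x|)^{-k-j})$. Hence $K$
agrees with a Schwartz function away from $0$. For $k\ge2$ it is continuous. For
$k=1$ it is the odd function
\[
 K(v)=i\pi\operatorname{sgn}v-i\int\chi(x)\frac{\sin(2\pi xv)}x\dd x .
\]
This proves the statements about $K$.

Comparing Fourier coefficients gives
\[
 b_k(v)-\sum_{m\ne0}\chi(m/X)\frac{\ee(mv)}{m^k}
 =X^{1-k}\sum_{l\in\Z}K\big(X(v+l)\big).
\]
The identity holds at every $v$. Indeed, both sides are continuous except when
$k=1$ and $v\in\Z$, and there both vanish. It produces the first sum in
\eqref{split}. The second sum comes from the trigonometric polynomial
$\sum_mc_m\chi(m/X)\ee(mv)$ and Poisson's formula
\[
 \sum_nW(n/X)\ee(nm\theta)=X\sum_l\widehat W\big(X(l-m\theta)\big).
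\]
The rest of $f$ is $\sum_md_m(1-\chi(m/X))\ee(mv)=O(X^{-k})$. There are $O(X)$
nonzero terms in \eqref{G}, so it contributes $O(1)$.\qed

\subsection{Proof of Lemma~\ref{lem:size}}

Let $X\ge q$ and $Y=\max\{X/Q,Q/X\}=e^{|w|}$. The first sum in \eqref{split} is
bounded by a constant times $\sum_{1\le n\ll X}(1+X\|n\theta+\gamma\|)^{-2}$.
Lemma~\ref{lem:spacing}, used with $j=\nu$ and with $j=\nu+1$, bounds this by
$O(\min\{X/q,Y\})$. This is acceptable in both \eqref{upper} and \eqref{profile}.

In the second sum only $0<|m|\le2X$ occurs. After summation over $l$, the index
$m$ contributes
\[
 O\big((X/|m|)^k(1+X\|m\theta\|)^{-k-2}\big).
\]
We distinguish four ranges.

(a) $|m|<q$. Consider those $m$ of one sign with $q_j\le|m|<q_{j+1}$, where
$j<\nu$. The points $m\theta$, together with $0$, are $1/(2q_{j+1})$-separated
modulo $1$. They contribute
\[
 \ll(X/q_j)^k(q_{j+1}/X)^{k+2}=r_j^k(q_{j+1}/X)^2 .
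\]
The total is $O(\Sigma_\nu(X))$.

(b) $q\le|m|\le Q/2$ and $q\nmid m$. By \eqref{cf},
$\|m\theta\|\ge\|mp/q\|-1/(2q)\ge\frac12\|mp/q\|$. Each block between two
consecutive multiples of $q$ therefore contributes
$O((X/q)^k(q/X)^{k+2})$. There are $O(X/q)$ blocks, so the total is $O(1)$.

(c) $|m|\geq q$ and $|m|>Q/2$. This range is empty unless $X>Q/4$. By
Lemma~\ref{lem:spacing} with $j=\nu+1$, it contributes $O((X/Q)^kY)$. This is
$O(1)$ if $X<Q$, and $O(Y^{k+1})$ in general.

(d) $m=aq$ with $0<|m|\le Q/2$. Here $ap$ is the nearest integer to $m\theta$,
and $\|m\theta\|\ge|a|/(2Q)$. For $X<Q$ the contribution is
\[
 \ll(X/q)^k\sum_{1\le a\le2X/q}\frac1{a(1+aX/Q)}
 \ll(X/q)^k\big(1+\log\min\{X/q,Q/X\}\big).
\]
This proves \eqref{upper}.

For \eqref{profile} we examine range (d) more closely. Its terms with $l\ne ap$
have $|l-m\theta|\ge1/2$, and they contribute $O(1)$. Its terms with $l=ap$ are
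\[
 X^kc_{aq}\,\chi(aq/X)\,\ee(aq\gamma)\,\widehat W(a\rho_\nu e^w).
\]
By \eqref{hfourier}, these are exactly the terms of $r_\nu^kh_\nu(w)$ as long as
$|a|q\le\min\{X,Q/2\}$. For larger $|a|$ we have $X^k|c_{aq}|\ll Y^k$, while
$\sum_{a\ne0}|\widehat W(a\rho_\nu e^w)|\ll Y$. So range (d) contributes
$r_\nu^kh_\nu(w)+O(Y^{k+1})$, which proves \eqref{profile}.\qed

\section{Proofs of the lemmas on spectral gaps}\label{app:gap}

\subsection{Proof of Lemma~\ref{lem:unique}}

Let $\psi_0(t)=\int\varphi_0(\tau)e^{-i\tau t}\dd\tau$, where
$0\ne\varphi_0\in C_c^\infty((-\varrho/2,\varrho/2))$. The function
$z\mapsto\int g(t)\psi_0(t)e^{-zt}\dd t$ is continuous on $-1<\Re z\le0$ and
holomorphic in the interior. It vanishes at $z=i\tau$ for
$|\tau-\tau_0|<\varrho/2$, since $\psi_0(t)e^{-i\tau t}$ then belongs to
$\mathcal S_I$. By Schwarz reflection it vanishes identically, so $g\psi_0=0$.
The function $\psi_0$ is entire and has isolated zeros. Hence $g=0$.\qed

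\subsection{Proof of Lemma~\ref{lem:cont}}

(a). Write $\psi(t)=\int\varphi(\tau)e^{-i\tau t}\dd\tau$. By \eqref{growth} and
Fubini's theorem, the integral equals
$\int\Phi_W(\varepsilon+i\tau)\varphi(\tau)e^{i\tau T}\dd\tau$. Integrate by
parts once, and use that $\Phi_W$ and $\Phi_W'$ are bounded on \eqref{rect}.

(b). Let $x=\varrho^2/4$. We have
\[
 e^{-(t-T)^2/(4T)}=\frac1i\sqrt{\frac T\pi}\int_{\Re z=x}e^{Tz^2-z(t-T)}\dd z ,
\]
so the integral in question equals
\[
 \frac1i\sqrt{\frac T\pi}\int_{\Re z=x}\Phi_W(\kappa+i\tau+z)\,e^{T(z+z^2)}\dd z .
\]
Replace the segment $|\Im z|\le\varrho$ by the other three sides of the rectangle
with vertices $\pm x\pm i\varrho$. This is allowed by \eqref{rect}, and the
factor $\Phi_W$ is bounded on the new contour, uniformly for $\tau\in I$. On the
left side of the rectangle, $\Re(z+z^2)\le-x/2$. On the rest of the contour,
$|\Im z|\ge\varrho$ and
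\[
 \Re(z+z^2)\le2x-(\Im z)^2\le-(\Im z)^2/2 .
\]
The estimate follows.\qed

\section{Proofs of the lemmas on grids}\label{app:grids}

Throughout this appendix the partial quotients of $\theta$ are bounded and
$f=b_k$. Consider the grids whose nonzero lattice vectors $(u,v)$ all satisfy
\begin{equation}\label{tame}
 |uv|\ge c_0\qquad\text{or}\qquad u=0,\ |v|\ge1 ,
\end{equation}
with a fixed $c_0>0$. For suitable $c_0$, this class contains $a_tP_*$ for all
$t\ge0$, as well as the whole orbit of any given admissible grid.

The nonzero lattice vectors of such grids have length bounded below. By Mahler's
compactness theorem \cite{Ca}, the grids form a relatively compact set. Also, the
sums of $(1+|\mathbf z|)^{-3}$ over $\mathbf z\in P$ and over
$\mathbf z\in\Lambda^*$ are uniformly bounded. A nonzero term in the second sum of
\eqref{E} has $c_0/|y|\le|x|\le2$. It follows that, for every $B$, the term of
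either sum indexed by $\mathbf z$ is
\begin{equation}\label{dom}
 O\big((1+|\mathbf z|)^{-B}\big),
\end{equation}
uniformly over these grids. In particular, $E_W$ is bounded on them.

\subsection{Proof of Lemma~\ref{lem:limit}}

The preceding remarks and \eqref{GE} show that $G_W$ is bounded, and that
$\Omega$ is nonempty, compact and invariant. The nonzero lattice vectors of
$a_tP_*$ with $u=0$ have length at least $e^t$, and all others have
$|uv|\ge c_0$. So every $P\in\Omega$ is admissible.

Write $a_{t_j}P_*=\mathsf g_jP$, with $t_j\to\infty$ and
$\mathsf g_j\to\mathrm{id}$. For fixed $t$ and large $j$ we have
$G_W(t_j+t)=E_W(a_t\mathsf g_jP)$. Index the two sums by the points of $P$ and of
its dual lattice. By \eqref{dom} we may pass to the limit term by term.

Each term tends to the corresponding term of $E_W(a_tP)$, except possibly for a
point $(u_P,0)\in P$. By admissibility there is at most one such point. Pass to a
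subsequence on which the second coordinate of $\mathsf g_j(u_P,0)$ is always
positive, always negative or always zero. The term then tends to
$C_PW(e^{-t}u_P)$, where $C_P$ is $K(0+)$, $K(0-)$ or $0$, respectively. If there
is no such point, put $C_P=u_P=0$. Continuity in $t$ also follows from
\eqref{dom}.\qed

\subsection{Proof of Lemma~\ref{lem:taylor}}

Write $a_tP=\xi+\Lambda$ and $\mu=e^{-t}$. By \eqref{conj} and
\eqref{dualshear}, $E_W(a_tP')$ equals
\[
 \sum_{\substack{(u,v)\in a_tP\\ v\ne0}}W(u+\mu^2bv+\mu c)K(v)
 +\sum_{\substack{(y,x)\in\Lambda^*\\ x\ne\mu^2by}}
 \widehat W(y)K^\flat(x-\mu^2by)\,\ee\big((y,x)\cdot\xi+\mu cy\big).
\]
Keep $a_tP$ fixed and regard each term as a function of $\mu\in[0,e^{-t}]$.
Define $E^{(j)}(a_tP)$ as the sum of the $j$-th Taylor coefficients at $\mu=0$,
over all $(u,v)\in a_tP$ with $v\ne0$ and all $(y,x)\in\Lambda^*\setminus\{0\}$.

A nonzero term of the first sum has $|u|\ll1+|v|$. Its derivatives in $\mu$ cost
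only powers of $|v|$, so they satisfy \eqref{dom}.

A nonzero term of the second sum has $c_0/|y|\le|x|\ll1+|y|$. Choose $\delta>0$
with $\delta^2|b|\le c_0/2$. If $\mu|y|\le\delta$, then
\[
 |x-\mu^2by|\ge\frac{c_0}{2|y|}.
\]
In this range the derivatives in $\mu$ cost only powers of $1+|y|$, and they too
satisfy \eqref{dom}. Taking $\mu=0$, we see that the series defining $E^{(j)}$
converge and are bounded and continuous in $t$.

Apply Taylor's theorem to all terms of the first sum, and to the terms of the
second sum with $|y|\le\delta e^t$. The total error is $O(e^{-Nt})$. The terms
with $|y|>\delta e^t$ contribute $O(e^{-Nt})$ to each $E^{(j)}$. They also
contribute $O(e^{-Nt})$ to $E_W(a_tP')$, by \eqref{dom} applied to the grid
$a_tP'$.\qed

\subsection{Proof of Lemma~\ref{lem:bohr}}

Put $\phi_0=\ee((y_0,x_0)\cdot\xi)$. We have
$\widehat{W_L}(y)=\widehat V(L(y-y_0))$, and distinct vectors of $\Lambda^*$ have
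distinct first coordinates. By dominated convergence, the second sum in \eqref{E}
tends to $\chi(x_0)x_0^{-k}\phi_0$.

For a Schwartz function $\varphi$, Poisson's formula gives
\[
 \frac1L\sum_{(u,v)\in P}V(u/L)\varphi(v)
 =\sum_{(y,x)\in\Lambda^*}\widehat V(Ly)\widehat\varphi(x)\,
 \ee\big((y,x)\cdot\xi\big)\longrightarrow\int\varphi .
\]
The same limit holds for $\varphi(v)=K(v)\ee(-x_0v)\mathbf 1_{v\ne0}$. Indeed,
$V\ge0$, and this function differs from a Schwartz function by an error which is
dominated by a smooth bump of arbitrarily small integral.

On $P$ we have $\ee(y_0u)=\phi_0\,\ee(-x_0v)$. So the first sum in \eqref{E}
tends to $\widehat K(x_0)\phi_0=(1-\chi(x_0))x_0^{-k}\phi_0$. Adding the two
limits proves the lemma.\qed

\subsection{Proof of Lemma~\ref{lem:pair}}

Assume that $\Omega$ contains no pair $P,\ S_{b,c}P$ with $(b,c)\ne(0,0)$. We
show that $(\theta,\gamma)$ is a Hecke pair.

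Put $|S_{b,c}|=\max\{|b|^{1/2},|c|\}$, so that $|a_{-r}Sa_r|=e^r|S|$ by
\eqref{conj}. The Lie algebras of the subgroups $\{S_{b,c}\}$, $\{a_t\}$ and
$\{U_{b,c}\}$ form a direct decomposition of the Lie algebra of the affine group.
Hence every element close to the identity is a product $Sa_\tau U$ of elements of
these subgroups which are close to the identity.

We use the following observation twice. Suppose that $P_j\in\Omega$ and
\begin{equation}\label{close}
 P_j'=S_ja_{\tau_j}U_jP_j,\qquad S_j,\ a_{\tau_j},\ U_j\to\mathrm{id},
\end{equation}
with $S_j\ne\mathrm{id}$. Put $\ell_j=-\log|S_j|$, which tends to $+\infty$.
Conjugation by $a_{-\ell_j}$ gives the first factor size one, leaves the second
unchanged, and contracts the third. Thus, along a subsequence,
\begin{equation}\label{blowup}
 a_{-\ell_j}P_j\to P\in\Omega,\qquad a_{-\ell_j}P_j'\to SP,\qquad|S|=1 .
\end{equation}
By our assumption, $SP\notin\Omega$.

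\smallskip
\emph{Step 1: $\Omega$ contains a periodic orbit.} By compactness, any orbit in
$\Omega$ contains points $P_j$ and $P_j'=a_{t_j}P_j$, with $t_j\ge2$, which have a
common limit. They satisfy \eqref{close}. If $S_j\ne\mathrm{id}$ for infinitely
many $j$, then \eqref{blowup} gives $SP\in\Omega$, which is impossible. So for a
large $j$ the grid $P=P_j$ satisfies
\[
 a_TP=U_{b,c}P,\qquad T=t_j-\tau_j>1,
\]
for some $b,c$. Put $b_0=b/(1-e^{2T})$, $c_1=c/(1-e^T)$ and
$P_0=U_{b_0,c_1}P$. By \eqref{conj} we have $a_TP_0=P_0$, and $a_{-nT}P\to P_0$
as $n\to\infty$. Hence $P_0\in\Omega$.

\smallskip
\emph{Step 2: $P_*$ is a shear of a periodic grid.} Choose $t_j\to\infty$ with
$a_{t_j}P_*\to P_0$, and write \eqref{close} for $P_j=P_0$ and
$P_j'=a_{t_j}P_*$. Suppose that $e^{t_j}|S_j|\to\infty$ along a subsequence. Then
$t_j-\ell_j\to\infty$, so the limit $SP$ in \eqref{blowup} belongs to $\Omega$,
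which is impossible. Therefore $e^{t_j}|S_j|$ is bounded. Apply $a_{-t_j}$ to
\eqref{close} and pass to a subsequence. We obtain $P_*=SP_1$, where $S$ is one
of the maps $S_{b,c}$ and $P_1$ lies on the compact orbit of $P_0$.

\smallskip
\emph{Step 3: the arithmetic conclusion.} The map $S$ preserves second
coordinates. So the second coordinates of $P_1$ form the set $\gamma+M$, where
$M=\Z+\theta\Z$. From $a_TP_1=P_1$ we get $\lambda(\gamma+M)=\gamma+M$ with
$\lambda=e^T>1$. Taking differences gives $\lambda M=M$.

In particular $\lambda$ and $\lambda^{-1}$ lie in $M$. Since $M\cap\Q=\Z$, the
number $\lambda$ is irrational, so $\lambda=l+n\theta$ with integers $l$ and
$n\ne0$. The relation $\lambda\theta\in M$ is then a quadratic equation for
$\theta$ over $\Z$. Finally, $(\lambda-1)\gamma\in M$ gives
$\gamma\in\Q(\theta)$.\qed

\end{document}
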